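# Loop equations and the AGT correspondence for all simple gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Nekrasov partition function of pure $\mathcal N=2$ Yang–Mills theory with any simple gauge group is the norm of a Whittaker vector for a possibly twisted W-algebra. This was conjectured by Keller, Mekareeya, Song and Tachikawa, and was known for simply-laced groups. We also prove, for every simple group, the Nakajima–Yoshioka blowup equations and the Kyiv formula conjectured by Bonelli, Globlek and Tanzini. The link to the W-algebra is a quantized form of the loop equations of Eynard, Belliard and Marchal.

## 1. Results

Let $G$ be a simply connected simple complex group. Denote its Cartan subalgebra by $\mathfrak h$, its Weyl group by $W$, its coroot lattice by $Q\subset\mathfrak h$, and its dual Coxeter number by $h$. Short coroots have square length 2, and $n^2=(n,n)$. "Generic" means outside a countable union of hypersurfaces.

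Let $\mathcal U^d$ be the Uhlenbeck space of framed $G$-instantons of charge $d$ [BFG]. It is an affine cone of dimension $2dh$ with an action of $G\times GL_2$. The Nekrasov function is defined by equivariant integration:
$$Z=\sum_{d\ge0}q^dZ_d,\qquad Z_d(a,\varepsilon_1,\varepsilon_2)=\int_{\mathcal U^d}1,\qquad a\in\mathfrak h .$$
The integral over a vector space is the inverse product of the weights of its coordinates. Each $Z_d$ is rational, homogeneous of degree $-2dh$, and symmetric in $\varepsilon_1,\varepsilon_2$.

Attach to $G$ a simply-laced Lie algebra $\mathfrak s$ with a diagram automorphism $o$ of order $r$:

| $G$ | $\mathfrak s$ | $r$ | $h$ | degrees of the basic invariants of $\mathfrak s$ not fixed by $o$ |
|---|---|---|---|---|
| $A,D,E$ | $\operatorname{Lie}G$ | 1 | Coxeter number | none |
| $B_n$ | $A_{2n-1}$ | 2 | $2n-1$ | $3,5,\dots,2n-1$ |
| $C_n$ | $D_{n+1}$ | 2 | $n+1$ | $n+1$ |
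| $F_4$ | $E_6$ | 2 | 9 | $5,9$ |
| $G_2$ | $D_4$ | 3 | 4 | $4,4$ (distinct eigenvalues) |

Let $\mathfrak c$ be the Cartan subalgebra of $\mathfrak s$, with roots of square length 2, and put $\zeta=-\varepsilon_2/\varepsilon_1$. Take Heisenberg currents $X^u$, $u\in\mathfrak c$, with $X^u(z)X^v(z')\sim\zeta\langle u,v\rangle(z-z')^{-2}$. The W-algebra $\mathcal W$ is the common kernel of the screenings $\oint\exp(-\zeta^{-1}\int X^\gamma)$, where $\gamma$ runs over the simple roots of $\mathfrak s$. It has generators $W^j$ whose leading terms are basic invariant polynomials $\overline W^j$ on $\mathfrak c$. We choose them to be eigenvectors of $o$.

Identify $(\mathfrak c^o)^*$ with $\mathfrak h$ by sending the restricted simple roots of $\mathfrak s$ to the simple coroots of $G$. Let $F_a$ be the $o$-twisted Fock module with $X_0=(\zeta-1)\rho_{\mathfrak s}-a/\varepsilon_1$.

Let $W^\pm$ be the generator of weight $h$ that has a mode $\pm1/r$. The two coincide unless $G=G_2$. A *Whittaker vector* is a sum $|\mathcal G\rangle=\sum_d|\mathcal G_d\rangle$, with $|\mathcal G_d\rangle\in F_a$ of level $d/r$ and $|\mathcal G_0\rangle$ the vacuum, such that
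$$W^+_{1/r}|\mathcal G\rangle=|\mathcal G\rangle$$
and all other positive modes of the generators kill $|\mathcal G\rangle$. A Whittaker covector $\langle\mathcal G|$ is defined in the same way, using $W^-_{-1/r}$ and the negative modes.

**Theorem 1 (AGT).** For generic parameters the Whittaker vector and covector exist and are unique, and
$$Z_d(a,\varepsilon_1,\varepsilon_2)=c^d\,\langle\mathcal G_d|\mathcal G_d\rangle\qquad\text{for all }d .$$
The constant $c\ne0$ is independent of $a$ and $d$, so it can be absorbed into the normalization of $W^\pm$.

For $n\in Q$ define, with $\alpha$ running over the roots of $G$,
$$l_n=\prod_{\alpha(n)>0}\ \prod_{\substack{i,j\ge0\\ i+j<\alpha(n)}}(-\alpha(a)-i\varepsilon_1-j\varepsilon_2)\prod_{\substack{i,j\ge1\\ i+j\le\alpha(n)}}(\alpha(a)+i\varepsilon_1+j\varepsilon_2).$$

**Theorem 2 (blowup equations).** For $0\le j\le 2h-1$,
$$\sum_{n^2/2+d_1+d_2=d}\frac{E^j}{l_n}\,Z_{d_1}(a+\varepsilon_1n,\varepsilon_1,\varepsilon_2-\varepsilon_1)\,Z_{d_2}(a+\varepsilon_2n,\varepsilon_1-\varepsilon_2,\varepsilon_2)=\delta_{j0}\,Z_d(a,\varepsilon_1,\varepsilon_2),$$
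where $E=(a,n)+(\varepsilon_1+\varepsilon_2)n^2/2+\varepsilon_1d_1+\varepsilon_2d_2$.

Let $\alpha_i$ and $\beta_i$ be the simple affine roots and coroots of $G$, with $0$ the affine node. Put $r_i=\beta_i^2/2$. Let $B(\sigma)=\prod_\alpha\mathsf G(1+\alpha(\sigma))^{-1}$, where $\mathsf G$ is the Barnes function and $\alpha$ runs over the roots of $G$.

**Theorem 3 (Kyiv formula).** For generic $\sigma\in\mathfrak h$ and every $\eta\in\mathfrak h$, the series
$$\tau_0=\sum_{n\in Q}\sum_{d\ge0}e^{(\eta,n)}\,t^{(\sigma+n)^2/2+d}\,B(\sigma+n)\,Z_d(\sigma+n,1,-1)$$
is the zeroth component of a formal series solution of the non-autonomous Toda system
$$(t\partial_t)^2\log\tau_i=-r_i^2\,t^{1/h}\prod_j\tau_j^{-\alpha_j(\beta_i)} .$$

This is the system of [BGT], up to constant rescalings of $t$ and the $\tau_i$.

### Previous results and what is new

Theorem 1 is the conjecture of [KMST], which extends [AGT]. It was proved in type $A$ by Schiffmann–Vasserot [SV] and Maulik–Okounkov [MO]. Braverman–Finkelberg–Nakajima [BFN] proved it in types $A,D,E$ and left the other types open. For $B_2,B_3,C_n,F_4,G_2$ it was checked at $d=1$ in [KMST]. Theorem 1 is new for $B_n,C_n,F_4,G_2$. It concerns partition functions: we do not construct the action on intersection cohomology that [BFN] also expect.

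Nakajima and Yoshioka [NY] proved the blowup equations for $SL_n$ and derived the general case under assumptions on the moduli spaces. The general case is used to compute exceptional instantons [KS]. The Kyiv formula is known for $SL_2$ [BS, GL]. For general $G$ it was proposed and checked to low order in [BGT]. To my knowledge, Theorems 2 and 3 are new for every group outside type $A$.

### Method

Eynard, Belliard and Marchal [EBM] attach current correlators to a differential system $d\Psi=\Phi\Psi$. They show that inserting a Casimir field produces an invariant polynomial of $\Phi$, deformed by the other insertions. The singularities of the W-currents can therefore be read off from those of $\Phi$.

We apply this idea with $\Phi$ replaced by a current of generic level that has an irregular singularity of slope $1/(rh)$. The resulting loop equations (Lemma 8) are the Whittaker conditions. They need no explicit formula for the generators.

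The other half of the proof extracts $Z$ from Braverman's formula for instantons with a surface defect [B], using a graph space in the manner of Givental. Relating cosets, blowups and tau functions follows Nekrasov [N] and Bershtein–Feigin–Trufanov [BFT], who treat $\mathfrak{sl}_2$. Lemma 2 is a form of the dynamical Weyl group of Etingof and Varchenko.

## 2. Toda eigenfunctions

Let $\hat{\mathfrak h}=\mathfrak h\oplus\mathbb C\Lambda\oplus\mathbb C\delta$, where $\Lambda$ and $\delta$ are isotropic, orthogonal to $\mathfrak h$, and $(\Lambda,\delta)=1$. Then $\beta_0=\delta-\vartheta^\vee$, with $\vartheta$ the highest root. The affine root $\alpha+j\delta$ is the linear function taking the value $\alpha(\sigma)+j\kappa$ on $\sigma+\kappa\Lambda+\mathbb C\delta$. Thus $(\xi,\beta_i)=r_i\alpha_i(\xi)$.

Let $\hat Q_+$ be the monoid generated by all $\beta_i$, and $Q_+$ the one generated by those with $i\neq0$. Write $|\theta|$ for the height, extended linearly to $\hat{\mathfrak h}$. Then $|\delta|=h$.

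We work with formal series in symbols $e^\xi$, on which $f(\partial)e^\xi=f(\xi)e^\xi$. Put
$$H=\tfrac12\partial^2-\sum_ir_ie^{\beta_i}.$$
For generic $\xi$ there is a unique eigenfunction $\Psi_\xi=\sum_{\theta\in\hat Q_+}J_\theta(\xi)e^{\xi+\theta}$ with $J_0=1$. It is given by
$$\big((\xi,\theta)+\theta^2/2\big)J_\theta=\sum_ir_iJ_{\theta-\beta_i},\tag{1}$$
where $J_\theta=0$ for $\theta\notin\hat Q_+$. By triangularity, every series supported in $\xi+\hat Q_+$ has a unique expansion in the $\Psi_{\xi+\theta}$.

Let $H_f$ be the analogous operator on $\mathfrak h$, without the term $i=0$. Its eigenfunctions are $\phi_\sigma=\sum_{\gamma\in Q_+}J_\gamma(\sigma)e^{\sigma+\gamma}$. Set
$$\Delta(\sigma)=\prod_{\alpha>0}\alpha(\sigma),\qquad \Pi(\sigma)=\prod_{\alpha>0}\Gamma(1+\alpha(\sigma)),\qquad\tilde\phi_\sigma=\phi_\sigma/\Pi(\sigma).$$

Consider operators $\sum_\nu e^\nu f_\nu(\partial)$ with $f_\nu$ rational and $\nu$ in a translate of $\hat Q_+$. Filter them by giving $e^\nu f(\partial)$ the degree $2|\nu|+\deg f$.

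**Lemma 1.** There is an operator $\mathsf U$ with $\mathsf Ue^\xi=\Psi_\xi$ such that $A\mapsto\mathsf U^{-1}A\mathsf U$ preserves the filtration. In particular, if $\deg A\le m$, the coefficient of $\Psi_{\xi+\nu}$ in $A\Psi_\xi$ has degree at most $m-2|\nu|$ in $\xi$. The same holds for $\phi_\sigma$.

*Proof.* We have $\deg[A,A']\le\deg A+\deg A'-1$ and $\deg H=2$. Remove the terms $e^\theta f_\theta(\partial)$, $\theta\ne0$, from $H$ in order of height, by conjugating with $\exp S_\theta$, where
$$S_\theta=-e^\theta f_\theta(\partial)\big/\big((\theta,\partial)+\theta^2/2\big).$$
Inductively $\deg S_\theta\le1$, so each conjugation preserves the filtration. The product $\mathsf U$ of these exponentials satisfies $\mathsf U^{-1}H\mathsf U=\partial^2/2$. ∎

Fix a node $i$, with reflection $s_i$, and put
$$I_\eta=\sum_{m\ge0}\frac{e^{\eta+m\beta_i}}{m!\,\Gamma(1+\alpha_i(\eta)+m)} .$$
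Call a series *$i$-finite* if each of its homogeneous components in the variables $e^{\beta_j}$, $j\ne i$, is a finite combination of the $I_\eta$. On such series define $T_i$ by $T_iI_\eta=I_{s_i\eta}$.

**Lemma 2.** The operator $T_i$ commutes with $e^{-\Lambda}$, and
$$T_i\frac{\Psi_\xi}{\Gamma(1+\alpha_i(\xi))}=\frac{\Psi_{s_i\xi}}{\Gamma(1-\alpha_i(\xi))}.$$
For $i\ne0$ we have $T_i\tilde\phi_\sigma=\tilde\phi_{s_i\sigma}$. One may apply $T_i$ term by term to the eigenfunction expansion of an $i$-finite series.

*Proof.* The series $I_\eta$ is an eigenfunction of $\partial^2/2-r_ie^{\beta_i}$ with eigenvalue $\eta^2/2$. Comparing coefficients gives
$$e^\nu I_\eta=I_{\eta+\nu}\ \text{ if }\alpha_i(\nu)=0,\qquad e^{-\beta_i/2}I_\eta=\frac{I_{\eta-\beta_i/2}-I_{\eta+\beta_i/2}}{\alpha_i(\eta)} .$$
Both rules are $s_i$-invariant. So $e^\nu$ preserves $i$-finiteness and commutes with $T_i$ whenever $\alpha_i(\nu)\in\mathbb Z_{\le0}$. The same therefore holds for $e^{-\Lambda}$ and $H$.

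Solve the eigenvalue equation in the basis $I_\eta$, by induction on the degree in the $e^{\beta_j}$, $j\neq i$. This shows that $\Psi_\xi/\Gamma(1+\alpha_i(\xi))$ is the unique $i$-finite eigenfunction starting with $I_\xi$, which gives the formula. The formula for $\tilde\phi$ follows because $s_i$ permutes the positive roots other than $\alpha_i$. The same induction shows that the expansion of an $i$-finite series has finitely many terms in each degree. ∎

**Lemma 3.** The coefficients of $\tilde\phi_\sigma$ are entire in $\sigma$. If $\alpha$ is a root and $\alpha(\sigma)\in\mathbb Z$, then $\tilde\phi_\sigma=\tilde\phi_{s_\alpha\sigma}$.

*Proof.* By (1), poles can lie only on the hyperplanes $\mathcal E_\theta:(\sigma,\theta)+\theta^2/2=0$, with $0\ne\theta\in Q_+$.

Let $\mathcal E$ be a hyperplane not parallel to $\ker\alpha_i$. At a generic point of $\mathcal E$ the triangular change of basis from $e^\eta$ to $I_\eta$ is holomorphic and invertible. By Lemma 2, regularity along $\mathcal E$ is equivalent to regularity along $s_i\mathcal E$. Likewise, an identity $\tilde\phi_\sigma=\tilde\phi_{\sigma+\nu}$ on $\mathcal E$ is equivalent to $\tilde\phi_\sigma=\tilde\phi_{\sigma+s_i\nu}$ on $s_i\mathcal E$.

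Suppose $\theta$ is not proportional to a coroot. Move it into $-Q_+$ by simple reflections. Each step changes only one coefficient, so some intermediate vector has coefficients of both signs. The corresponding hyperplane is not of the form $\mathcal E_{\theta'}$. Hence there is no pole along $\mathcal E_\theta$.

The remaining hyperplanes reduce in the same way to those parallel to some $\ker\alpha_i$. It suffices to treat $\alpha_i(\sigma)=-m$ with $m\ge1$ an integer. At a generic point of this hyperplane, the only vanishing factor in (1) is the one with $\theta=m\beta_i$. The resulting simple pole is cancelled by the zero of $1/\Pi$.

The limit of $\tilde\phi_\sigma$ is thus an eigenfunction supported in $s_i\sigma+Q_+$. Its leading coefficient is $1/\big(m!\prod_{0<\alpha\ne\alpha_i}\Gamma(1+\alpha(\sigma))\big)=1/\Pi(s_i\sigma)$. So it equals $\tilde\phi_{s_i\sigma}$. ∎

## 3. A formula for the Nekrasov function

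### 3.1 Geometric input

We use the following facts from [BFG]. Framed instantons are $G$-bundles on $\mathbb P^1_w\times\mathbb P^1_x$ trivialized on $\{w=\infty\}\cup\{x=\infty\}$. Equivalently, they are based maps from $\mathbb P^1_w$ to Kashiwara's affine Grassmannian. Adding a Borel reduction along $x=0$, compatible with the framing, gives based maps to Kashiwara's flag scheme.

The based maps of degree $\theta=\sum\theta_i\beta_i$ form a smooth connected variety of dimension $2|\theta|$. Its closure in the product of $\mathcal U^{\theta_0}$ and the scheme of based quasi-maps is an affine cone $\mathcal Z^\theta$. We replace it by its normalization, which does not change integrals.

The big cell of the flag scheme is the pro-unipotent group $\mathbf N=\{g\in G[[1/x]]:g|_{x=\infty}\in N_-\}$. A map that meets the big cell is a rational $\mathbf N$-valued function $g(w)$. Write $g=u\bar g$ with $\bar g=g|_{x=\infty}$.

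The Plücker vectors of the map are $P_i(w)g(w)v_i$, where $v_i$ is the highest vector of the $i$-th fundamental module of the affine algebra of $G$. They are polynomials in $w$ of degree at most $\theta_i$. The zeros of $P_0$ are the jumping lines $w=\text{const}$ of the bundle. Let $P'(x)$ be the monic polynomial of the jumping lines $x=\text{const}$.

The coefficients of $P'$ and of the Plücker vectors are regular functions on $\mathcal Z^\theta$. The only common zero of the nonconstant ones is the vertex. So the coordinate ring is integral over the subring they generate, and a subset on which each of them is bounded is relatively compact. The same holds for $\mathcal U^d$, using $P'$ and the zeroth Plücker vector.

Braverman's theorem [B] holds for every $G$. It identifies $\int_{\mathcal Z^\theta}1$ with a Whittaker coefficient for the Kac–Moody algebra with simple roots $\beta_i$. In our notation,
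$$\int_{\mathcal Z^\theta}1=\varepsilon_1^{-2|\theta|}J_\theta\big((a+\varepsilon_2\Lambda)/\varepsilon_1\big).\tag{2}$$
The normalization is fixed by $\mathcal Z^{\beta_i}=\mathbb A^2$, which has weights $\varepsilon_1$ and $\alpha_i(a+\varepsilon_2\Lambda)+\varepsilon_1$.

**Lemma 4.** (a) Suppose a sequence of bundles converges in $\mathcal U^d$, and the limit of $P_0$ has no zero on $|w|=1$. Then the functions $u$ are eventually holomorphic, and converge uniformly, on $A\times\{|x|\ge R\}$, for some $R$ and some annulus $A$ around $|w|=1$.

(b) If $u$ is holomorphic on $A\times\{|x|>R\}$, then the zeros of $P'$ lie in $|x|\le R$.

*Proof.* The framing extends along the lines $w=\text{const}$ to a trivialization over $\{P_0\ne0\}$. It extends along the lines $x=\text{const}$ to a trivialization over $\{P'\ne0\}$. The transition function between them is $u$.

In a faithful representation, $(P_0P')^mu$ is therefore a polynomial in $w,x$ of bounded degree, for some $m$ depending only on $d$. Its coefficients are polynomials in those of $P_0$ and $P'$ and in the Taylor coefficients of $u$ at $(\infty,\infty)$. So they are regular on $\mathcal U^d$. This proves (a).

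In (b), the second trivialization extends over the general point of each line $x=c$ with $|c|>R$. By Hartogs' theorem it extends over the whole line, so the line is not jumping. ∎

### 3.2 The graph space

**Proposition 5.** We have
$$|W|\,Z_d(\sigma,1,\kappa)=\sum_{y\in W}\sum_{\gamma\in Q_+}\frac{\Delta(y\sigma-\gamma)}{\Delta(y\sigma)}\,J_{d\delta-\gamma}(y\sigma+\kappa\Lambda)\,J_\gamma(-y\sigma).\tag{3}$$

*Proof.* **Step 1: the space.** Put $\theta=d\delta$. Let $Y^\circ$ be the variety of maps of degree $\theta$ to the flag scheme whose projection to the Grassmannian is based. Its points are framed bundles with a degree-zero Borel reduction along $x=0$, with no condition on the reduction at $w=\infty$. It is smooth and connected, since it fibres over the flag variety of $G$ with fibre the space of based maps.

For $i\ne0$, project the $i$-th Plücker vector to the top component $V_i$ of the fundamental module. This $V_i$ is the $i$-th fundamental representation of $G$. The projections describe the reduction, so we get an injective morphism
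$$Y^\circ\to\mathcal U^d\times\prod_{i\neq0}\mathbb P\big(V_i\otimes\mathbb C[w]_{\le\theta_i}\big).$$
Let $Y$ be the normalization of the closure of the image. It contains $Y^\circ$ as a dense open subset, carries an action of $G\times(\mathbb C^*)^2$, and is proper over $\mathcal U^d$.

A general bundle is trivial on $x=0$. The fibre of $Y$ over it is the flag variety of $G$, on which the bundles $\mathcal O_i(1)$ restrict to the fundamental line bundles.

A torus fixed point of $Y$ lies over the vertex of $\mathcal U^d$. Its other coordinates are $w^{\theta_i-\gamma_i}yv_i$, for some $y\in W$ and $\gamma=\sum\gamma_i\beta_i\in Q_+$ with $\gamma_i\le\theta_i$.

Let $Y_\gamma$ be the analytic open subset on which each $P_i$ has $\theta_i-\gamma_i$ zeros in $|w|<1$ and none on $|w|=1$. Here $\gamma_0=0$. This subset contains the fixed points of type $(y,\gamma)=(1,\gamma)$.

We claim that $Y_\gamma$ is isomorphic, equivariantly for the compact torus, to the open subset
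$$V_\gamma\subset\mathcal Z^{\theta-\gamma}\times\mathcal Z^\gamma_\infty\times N_- .$$
Here $\mathcal Z^\gamma_\infty$ is $\mathcal Z^\gamma$ in the coordinate $1/w$. The subset $V_\gamma$ is defined by requiring the zeros of the $P_i$ to lie in $|w|<1$ for the first factor and in $|w|>1$ for the second.

**Step 2: the claim for maps.** Call a rational $\mathbf N$-valued function *inner* if its poles lie in $|w|<1$ and it equals 1 at $w=\infty$. Call it *outer* if its poles lie in $|w|>1$, including $\infty$.

A function with no poles on the unit circle factors uniquely as inner times outer, and also as outer times inner. This follows from partial fractions and induction along the lower central series of $\mathbf N$. Each coefficient of a factor is computed by finitely many products and Cauchy integrals.

For $g=u\bar g\in Y_\gamma\cap Y^\circ$, the factor $u$ is inner. Write
$$\bar g=\bar g_{\rm in}\bar g_{\rm out},\qquad g=m_{\rm out}m_{\rm in},$$
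and send $g$ to the pair $(m_{\rm in},\bar g_{\rm out})$.

Left multiplication by a function regular at a point preserves both the extendability of the map at that point and the orders of the $P_i$ there. So $m_{\rm in}$ is a based map of degree $\theta-\gamma$. Similarly $\bar g_{\rm out}$ is a map of degree $\gamma$ to the finite flag variety. It is the product of $\bar g_{\rm out}(0)\in N_-$ and a map based at $w=0$.

Conversely, given such a pair, factor $\bar g_{\rm out}m_{\rm in}^{-1}=k_{\rm in}^{-1}k_{\rm out}$ and put $g=k_{\rm in}\bar g_{\rm out}=k_{\rm out}m_{\rm in}$. These constructions are equivariant, mutually inverse biholomorphisms between dense open subsets of $Y_\gamma$ and $V_\gamma$.

**Step 3: extension.** Both spaces are normal. By Riemann's extension theorem it suffices to show that each map takes convergent sequences to bounded ones. The Plücker coefficients of the images converge, by the Cauchy formulas, and the conditions on the zeros of the $P_i$ persist in the limit. It remains to bound the zeros of $P'$.

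By Lemma 4(a), the function being factored is holomorphic and converges uniformly on $A\times\{|x|\ge R\}$. At $x=\infty$ the limit is a loop in $N_-$, so it lies in the open Birkhoff cell of the loop group of $G$. For some $R'$, all late terms of the sequence therefore have Birkhoff factorizations for $|x|>R'$, holomorphic in $x$. By uniqueness, their expansions in $1/x$ are the factors of Step 2. Lemma 4(b) now bounds the zeros of $P'$. This proves the claim.

**Step 4: localization.** Set $(a,\varepsilon_1,\varepsilon_2)=(\sigma,1,\kappa)$. By the claim, $Y_\gamma$ contains exactly one fixed point. By (2), its equivariant multiplicity is
$$J_{\theta-\gamma}(\sigma+\kappa\Lambda)\,J_\gamma(-\sigma)/\Delta(\sigma).$$

Up to a common sign, the classes $c_1(\mathcal O_i(1))$ are the fundamental-weight coordinates of an $\mathfrak h$-valued class $p$ that restricts to $\sigma-\gamma$ at this point. The other fixed points are its $W$-translates. So the right side of (3) is $\int_Y\Delta(p)$.

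The degree of $\Delta$ is the relative dimension of $Y\to\mathcal U^d$. Hence $\Delta(p)\cap[Y]$ pushes forward to $[\mathcal U^d]$ times the integral of $\Delta(p)$ over a general fibre. That integral does not depend on $d$, and the case $d=0$ shows that it equals $|W|$. ∎

### 3.3 Simplifying the formula

Put $q=e^\delta$ and expand
$$\Phi(\sigma,\kappa):=\frac{e^{-\kappa\Lambda}\Psi_{\sigma+\kappa\Lambda}}{\Pi(\sigma)}=\sum_{d\ge0}\sum_{\mu\in Q}q^dc_{d,\mu}(\sigma,\kappa)\,\tilde\phi_{\sigma+\mu}.$$
Lemma 2 gives $c_{d,y\mu}(y\sigma,\kappa)=c_{d,\mu}(\sigma,\kappa)$ for $y\in W$. For fixed $d$, the support in $\mu$ is thus a $W$-invariant subset of $-d\vartheta^\vee+Q_+$, so it is finite.

Let $\mathcal L$ be the linear functional on finite combinations of the $\tilde\phi_{\sigma+\mu}$ that sends each of them to 1.

**Proposition 6.** $Z(\sigma,1,\kappa;q)=\mathcal L\,\Phi(\sigma,\kappa)$. That is, $Z_d=\sum_\mu c_{d,\mu}$.

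*Proof.* Let $\mathrm{CT}$ denote the coefficient of $e^0$. The operator $H_f$ is symmetric for the pairing $\mathrm{CT}(FF')$. So the coefficient of $\phi_\sigma$ in a series $F$ is $\mathrm{CT}(\phi_{-\sigma}F)$. Formula (3) becomes $|W|Z_d=\sum_\mu c_{d,\mu}K_\mu$, where
$$K_\mu(\sigma)=\sum_{y\in W}\frac{\Pi(y\sigma)}{\Delta(y\sigma)}\,\mathrm{CT}\big(\phi_{-y\sigma}\,\Delta(\partial)\tilde\phi_{y(\sigma+\mu)}\big).$$
Each $K_\mu$ is rational, and $K_0=|W|$. We show that $K_\mu=|W|$ for all $\mu$.

*The degree is at most zero.* The term $y$ vanishes unless $\nu=-y\mu\in Q_+$. In that case $\Pi(y\sigma)/\Pi(y\sigma-\nu)$ has degree $2|\nu|$. By Lemma 1, the coefficient of $\phi_{y\sigma}$ in $\Delta(\partial)\phi_{y\sigma-\nu}$ has degree at most $\deg\Delta-2|\nu|$.

*There are no poles.* The reflection formula for $\Gamma$ gives
$$K_\mu=\prod_{\alpha>0}\frac{\pi}{\sin\pi\alpha(\sigma)}\ \sum_y\operatorname{sgn}(y)\,\mathrm{CT}\big(\tilde\phi_{-y\sigma}\,\Delta(\partial)\tilde\phi_{y(\sigma+\mu)}\big).\tag{4}$$
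By Lemma 3 the sum is entire, and the terms $y$ and $ys_\alpha$ cancel when $\alpha(\sigma)\in\mathbb Z$. Hence $K_\mu$ is a constant.

*The constant does not depend on $\mu$.* Take $\sigma=\sigma_0+\epsilon\alpha^\vee$, with $\sigma_0$ generic subject to $\alpha(\sigma_0+\mu)=1$. Put
$$F_y(\epsilon)=\tilde\phi_{y(\sigma+\mu)}-\tilde\phi_{y(\sigma+\mu-\alpha^\vee)} .$$
Then $F_{ys_\alpha}(\epsilon)=-F_y(-\epsilon)$, and $F_y(0)=0$ by Lemma 3. So the coefficients of $F_y$ and $F_{ys_\alpha}$ vanish at $\epsilon=0$ and have the same first derivatives there. Also $\tilde\phi_{-y\sigma_0}=\tilde\phi_{-ys_\alpha\sigma_0}$.

In the expression (4) for $K_\mu-K_{\mu-\alpha^\vee}$, the sum is therefore $O(\epsilon^2)$, while the prefactor has a simple pole. Thus $K_\mu=K_{\mu-\alpha^\vee}$, and the coroots generate $Q$. ∎

For example, for $SL_2$ with $\nu=\alpha(\sigma)$, the proposition gives the known value
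$$Z_1=\frac1{\nu(\nu-1)(\kappa+1-\nu)}-\frac2{(\nu^2-1)\kappa}+\frac1{\nu(\nu+1)(\kappa+1+\nu)}=\frac{2}{\kappa((\kappa+1)^2-\nu^2)}.$$

## 4. The blowup equations

Expand
$$e^{-\Lambda}\Psi_\xi=\sum_{\eta\in\xi-\Lambda+\hat Q_+}C(\xi,\eta)\,\Psi_\eta.\tag{5}$$
For $\xi=\sigma+\kappa\Lambda$, define $C_k$ to be the homogeneous function of degree $-2kh$ with
$$C_k(\sigma,1-\kappa,\kappa)=C(\xi,\xi-\Lambda+k\delta).$$
In particular $C_0=1$, and $C_k=0$ for $k<0$.

**Proposition 7.** $C_k=Z_k$ for all $k\geq0$.

*Proof of Proposition 7 and Theorem 2.* **Step 1: all coefficients in (5).** For an affine root $\hat\alpha$ put $\varrho(\hat\alpha)=\Gamma(1+\hat\alpha(\eta))/\Gamma(1+\hat\alpha(\xi))$. Applying $T_i$ to (5) gives
$$C(\xi,\eta)\,\varrho(\alpha_i)=C(s_i\xi,s_i\eta)\,\varrho(-\alpha_i).$$

Write $\eta=\xi-\Lambda+n+(n^2/2+k)\delta$ with $n\in Q$. The translation $t_n$ in the affine Weyl group sends $\eta-\xi$ to $-\Lambda+k\delta$. It sends $\xi$ to $\sigma+\kappa n+\kappa\Lambda$ modulo $\delta$. Following a reduced word for $t_n$, we get
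$$C(\xi,\eta)=C_k(\sigma+\kappa n,1-\kappa,\kappa)\prod_{\hat\alpha>0,\ t_n\hat\alpha<0}\frac{\varrho(-\hat\alpha)}{\varrho(\hat\alpha)}.$$
The product is over the roots $\alpha+j\delta$ with $m=\alpha(n)>0$, where $0\le j<m$ if $\alpha>0$, and $1\le j\le m$ if $\alpha<0$. For $0\le j\le m$,
$$\varrho(\alpha+j\delta)=\prod_{i=1}^{m-j}(\alpha(\sigma)+i+j\kappa),\qquad \varrho(-\alpha-j\delta)^{-1}=\prod_{i=0}^{m-j-1}(-\alpha(\sigma)-i-j\kappa).$$

Multiply the product by $\Pi(\sigma+n)/\Pi(\sigma)=\prod_{\alpha>0}\varrho(\alpha)$. Each $\alpha$ with $m>0$, of either sign, then contributes
$$\varrho(-\alpha)\prod_{j=1}^{m-1}\frac{\varrho(-\alpha-j\delta)}{\varrho(\alpha+j\delta)}.$$
This is its contribution to $1/l_n$. So
$$C(\xi,\eta)=\frac{\Pi(\sigma)}{\Pi(\sigma+n)}\,\frac{C_k(\sigma+\kappa n,1-\kappa,\kappa)}{l_n(\sigma,1,\kappa)},\tag{6}$$
and (5) reads
$$\Phi(\sigma,\kappa)=\sum_{n\in Q,\ k\ge0}q^{n^2/2+k}\,\frac{C_k(\sigma+\kappa n,1-\kappa,\kappa)}{l_n(\sigma,1,\kappa)}\,\Phi(\sigma+n,\kappa-1).\tag{7}$$

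**Step 2: moments.** With $V=e^{-\vartheta^\vee}$, the eigenvalue equation is
$$H_f\Phi=(\sigma^2/2-\kappa q\partial_q+qV)\Phi.\tag{8}$$
Its coefficient of $q$ shows that $V\tilde\phi_\sigma$ is a finite combination of the $\tilde\phi_{\sigma+\mu}$. Together with Proposition 6, it also gives
$$Z_1(\sigma,1,\kappa)=\mathcal L\,(\kappa+H_f-\sigma^2/2)^{-1}V\tilde\phi_\sigma .$$

The space $\mathcal U^1$ is the product of $\mathbb A^2$ and the closure of the minimal nilpotent orbit. Linear functions on the orbit have weight $\varepsilon_1+\varepsilon_2$ under $(\mathbb C^*)^2$ (see [KMST, §2.2]). Hence $Z_1=c_0\kappa^{1-2h}+O(\kappa^{-2h})$ as $\kappa\to\infty$, with $c_0$ a number.

Comparing the two expressions, $\mathcal LH_f^jV=0$ for $j<2h-2$, and $\mathcal LH_f^{2h-2}V=c_0\mathcal L$. Induction with (8) gives
$$\mathcal LH_f^j\Phi=\big((\sigma^2/2-\kappa q\partial_q)^j+\delta_{j,2h-1}c_0q\big)Z(\sigma,1,\kappa;q),\qquad0\le j\le2h-1 .$$

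Apply $\mathcal LH_f^j$ to (7). The terms containing $c_0q$ cancel, by the case $j=0$. Take the coefficient of $q^d$, and form the combination of these identities that corresponds to $(H_f-\sigma^2/2+\kappa d)^j$. For $d=n^2/2+d_1+d_2$ we have
$$\tfrac12(\sigma+n)^2-(\kappa-1)d_1-\tfrac12\sigma^2+\kappa d=(\sigma,n)+\tfrac12(1+\kappa)n^2+d_1+\kappa d_2 .$$
By homogeneity, we obtain the equations of Theorem 2 with $C_{d_2}$ in place of $Z_{d_2}$.

**Step 3: symmetry.** Let $d\geq1$ and assume $C_k=Z_k$ for $k<d$. Put
$$A_1=Z_d(a,\varepsilon_1,\varepsilon_2-\varepsilon_1),\qquad A_2=C_d(a,\varepsilon_1-\varepsilon_2,\varepsilon_2).$$
In the equations for $j=0$ and $j=1$, the sum of the terms with $d_1,d_2<d$ is symmetric under $\varepsilon_1\leftrightarrow\varepsilon_2$. So is the right side. Hence $A_1+A_2$ and $\varepsilon_1A_1+\varepsilon_2A_2$ are symmetric.

Solving these two linear relations shows that the exchange $\varepsilon_1\leftrightarrow\varepsilon_2$ interchanges $A_1$ and $A_2$. Thus $A_2=Z_d(a,\varepsilon_2,\varepsilon_1-\varepsilon_2)$, that is, $C_d=Z_d$. ∎

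## 5. Loop equations and the proof of Theorem 1

By homogeneity we may take $(a,\varepsilon_1,\varepsilon_2)=(\sigma,1-\kappa,\kappa)$. Put $\xi=\sigma+\kappa\Lambda$.

### 5.1 The Nekrasov function as a pairing

Let $\mathfrak K$ be the Kac–Moody algebra with simple roots $\beta_i$, Chevalley generators $e_i,f_i$, and Weyl vector $\hat\rho$. It is the $o$-twisted affinization of $\mathfrak s$ [K, Ch. 8].

Let $M_\xi$ be its Verma module of highest weight $-\xi-\hat\rho$. The level $k$ of this module satisfies $k+h_{\mathfrak s}=-\kappa$, where $h_{\mathfrak s}$ is the Coxeter number of $\mathfrak s$. Hence
$$\zeta=\frac{k+h_{\mathfrak s}}{k+h_{\mathfrak s}+1}.$$

Let $\Omega_\xi$, in the completion of $M_\xi$, and $\Omega^*_\xi$, in its dual, be defined by $e_i\Omega_\xi=\Omega_\xi$ and $\Omega_\xi^*f_i=-\Omega^*_\xi$, with top components pairing to 1. Inserting the Casimir operator shows that the pairings of their components of weight $-\xi-\hat\rho-\theta$ satisfy (1). So these pairings equal $J_\theta(\xi)$.

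Let $L$ be the integrable level one module with highest weight $\Lambda$ and highest vector $v_\Lambda$. For generic $\xi$,
$$M_\xi\otimes L=\bigoplus_\eta M_\eta\otimes S_\eta,\qquad\dim S_\eta=\dim L_{\xi-\eta}.$$
The vector $\Omega=\Omega_\xi\otimes v_\Lambda$ is again fixed by every $e_i$. So $\Omega=\sum\Omega_\eta\otimes\psi_\eta$ with $\psi_\eta\in S_\eta$. Similarly $\Omega^*=\Omega_\xi^*\otimes v_\Lambda^*=\sum\Omega^*_\eta\otimes\psi^*_\eta$.

Pairing $\Omega^*$ with $\Omega$ weight by weight, and comparing with (5), gives $C(\xi,\eta)=\psi^*_\eta(\psi_\eta)$. Write $S_d,\psi_d,\psi_d^*$ for the objects with $\eta=\xi-\Lambda+d\delta$. Proposition 7 becomes
$$Z_d(a,\varepsilon_1,\varepsilon_2)=\psi_d^*(\psi_d).\tag{9}$$

### 5.2 The loop equations

The space $M_\xi\otimes L$ is an $o$-twisted module over the vertex algebra $\mathcal A=V^k(\mathfrak s)\otimes L_1(\mathfrak s)$. Take $v\in\mathcal A$ homogeneous for $o$, for $\mathfrak c^o$, and for the conformal weight $\operatorname{wt}$. Each mode of $v$ shifts weights by an element of the root lattice of $\mathfrak K$. Call the height of that element the *degree* of the mode. Write $v_{[j]}$ for the mode of degree $j$, or zero if there is none. Consecutive modes differ in degree by $rh\ge2$.

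If $x$ is a current from either factor of $\mathcal A$, then $x_{[j]}\Omega=0$ for $j>1$, and $x_{[1]}\Omega=\chi(x)\Omega$ for a scalar $\chi(x)$. This scalar vanishes on the second factor. In the language of [EBM], the first factor plays the role of the connection and $\chi$ is its polar part.

**Lemma 8 (loop equations).** For every homogeneous $v\in\mathcal A$,
$$v_{[j]}\Omega=0\quad(j>\operatorname{wt}v),\qquad v_{[\operatorname{wt}v]}\Omega=\chi(v)\Omega .$$
Here $\chi(1)=1$, $\chi(x_{(-1)}v)=\chi(x)\chi(v)$, and $\chi(x_{(n)}v)=0$ for $n\le-2$. So $\chi(v)$ is the polynomial symbol of $v$ evaluated on the polar part, and it does not depend on $\sigma$. The corresponding statement holds for $\Omega^*$ and negative degrees.

*Proof.* We induct on the weight. It suffices to treat $x_{(n)}v$ with $x$ a current and $n\le-1$. Its weight is $N=\operatorname{wt}v-n$.

Choose $m$ so that $x_m$ is the first mode of $x$ of positive degree. The twisted Borcherds identity says
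$$\sum_{i\ge0}\binom mi z^{m-i}Y(x_{(n+i)}v,z)=\sum_{i\ge0}\binom ni\Big((-z)^ix_{m+n-i}Y(v,z)-(-z)^{n-i}Y(v,z)x_{m+i}\Big).$$
Take the part of degree $j\ge N$ and apply it to $\Omega$.

On the left, the terms with $i\ge1$ have weight less than $N$, so they vanish by induction. In the first terms on the right, $x_{m+n-i}$ has degree at most 0. The accompanying mode of $v$ has degree at least $j>\operatorname{wt}v$, so these terms vanish too.

In the remaining terms, $x_{m+i}\Omega=0$ unless $i=0$ and $x_m$ has degree 1. Therefore
$$(x_{(n)}v)_{[j]}\Omega=(-1)^{n+1}\chi(x)\,v_{[j-1]}\Omega .$$
By induction this vanishes unless $n=-1$ and $j=N$, when it equals $\chi(x)\chi(v)\Omega$.

For $\Omega^*$, take $x_m$ to be the first mode of nonnegative degree. The two groups of terms on the right then exchange roles. ∎

### 5.3 The module $S$

Arakawa, Creutzig and Linshaw prove that, for generic $k$, the commutant of the diagonal currents in $\mathcal A$ is isomorphic to $\mathcal W$ [ACL, Main Theorem 2]. We need the construction of this isomorphism, which we recall.

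Embed $V^k(\mathfrak s)$ in the Wakimoto algebra $\mathbb W$, whose Heisenberg currents $b^u$ have level $k+h_{\mathfrak s}$. Take the semi-infinite cohomology of $\mathbb W\otimes L_1(\mathfrak s)$ with respect to the diagonal loop algebra of the positive nilpotent subalgebra of $\mathfrak s$. By the tensor identity for the semi-regular bimodule, this cohomology is the Heisenberg algebra of the $b^u$ tensored with $L_1(\mathfrak s)$.

Elements of the commutant are cocycles. Their classes commute with the total Cartan currents $\hat u$, so they lie in the Heisenberg algebra generated by $X^u=b^u-\zeta\hat u$. The Wakimoto screenings induce the screenings that define $\mathcal W$. The resulting map from the commutant to $\mathcal W$ is the isomorphism.

The Wakimoto embedding is $o$-equivariant, and it gives twisted Wakimoto modules of every highest weight [Sz]. So the whole construction is $o$-equivariant. Consequently $S=\bigoplus_{d\ge0}S_d$ is an $o$-twisted $\mathcal W$-module, with $S_d$ at level $d/r$.

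**Lemma 9.** For generic parameters, $F_a$ is an irreducible $\mathcal W$-module with at most one Whittaker vector and at most one Whittaker covector, and $S\cong F_a$.

*Proof.* *Irreducibility and uniqueness.* Let the zero modes be $X_0=Tp$ with $T\to\infty$, where $p\in\mathfrak c^o$ is regular in $\mathfrak c$. For $m\ne0$, the operator $T^{1-\operatorname{wt}W^j}W^j_m$ tends to the oscillator $X^u_m$ with $u=d\overline W^j(p)$. These differentials form a basis of $\mathfrak c$.

So, for generic $a$, monomials in the negative modes of the generators span $F_a$, and monomials in the positive modes span its graded dual. This gives the first assertions.

*Highest weights.* Tensor the twisted Wakimoto module of highest weight $-\xi-\hat\rho$ with $L$ and with the twisted ghost Fock space. The top weight space of this complex is one-dimensional. The differential preserves weights and changes ghost number. So the top vector defines a nonzero cohomology class.

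The positive modes of $X$ kill this class, so it generates a twisted Fock module. The zero modes of the commutant act on the class by the same scalars as on $S_0$.

The zero modes of $b$ and $\hat u$ both act on the class by $-\sigma$ plus a constant. Since $1-\zeta=1/\varepsilon_1$, we get $X_0=-a/\varepsilon_1+p_0$, with $p_0$ independent of $a$.

To find $p_0$, compare conformal weights. By the Sugawara formula, the conformal weight of $S_0$ is a multiple of $\sigma^2$ plus a constant. In a Fock module it is $|X_0-(\zeta-1)\rho_{\mathfrak s}|^2/(2\zeta)$ plus a constant. The terms linear in $a$ give $p_0=(\zeta-1)\rho_{\mathfrak s}$.

Thus $S$ and $F_a$ have the same highest weight. An irreducible graded twisted module is determined by its highest weight [DLM], so $F_a$ is a subquotient of $S$.

*Dimensions.* By [K, Corollary 8.3 and Proposition 12.13],
$$\sum_d\dim L_{\Lambda-d\delta}\,q^d=\prod_{j\ge1}(1-q^j)^{-\dim\mathfrak c_j},$$
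where $\mathfrak c_j$ is the $e^{2\pi ij/r}$-eigenspace of $o$ in $\mathfrak c$. This is also the graded dimension of $F_a$. Hence $S\cong F_a$. ∎

### 5.4 End of the proof

The mode $W^j_m$ has degree $rhm$. For $m>0$ we have $\operatorname{wt}W^j\le rhm$, with equality only for $W^+_{1/r}$. For $r=1$ this holds because exactly one generator has the top weight $h$. For $r>1$, the $o$-fixed generators have $m\ge1$ and weight at most $h_{\mathfrak s}<rh$, and the others are listed in the table of §1.

By Lemma 8, $\psi=\sum_d\psi_d$ is killed by all positive modes of the generators except one:
$$W^+_{1/r}\psi=c_+\psi .$$
Likewise $\psi^*=\sum_d\psi_d^*$ is killed by all negative modes, except that $\psi^*W^-_{-1/r}=c_-\psi^*$. The constants $c_\pm$ do not depend on $a$.

If $c_+=0$, the proof of Lemma 9 gives $\psi_1=0$. Then $Z_1=0$ by (9), which is false. Similarly $c_-\ne0$.

So $|\mathcal G_d\rangle=c_+^{-d}\psi_d$ and $\langle\mathcal G_d|=c_-^{-d}\psi_d^*$ are the components of the Whittaker vector and covector. Equation (9) is Theorem 1, with $c=c_+c_-$. ∎

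## 6. Proof of Theorem 3

The associated graded algebra of the filtration in Lemma 1 is commutative. In it, let $E_\nu$ and $p_\nu$ be the symbols of $\mathsf U^{-1}e^\nu\mathsf U$ and $\mathsf U^{-1}(\nu,\partial)\mathsf U$. Then $E_{\nu+\nu'}=E_\nu E_{\nu'}$. Also $E_{\delta/h}=e^{\delta/h}$, because $J_\theta(\xi)$ is unchanged when $\xi$ is shifted along $\delta$.

The commutator with $\mathsf U^{-1}H\mathsf U=\partial^2/2$ induces on symbols the derivation $D(e^\nu f(\xi))=(\nu,\xi)e^\nu f(\xi)$. We have
$$[H,e^\nu]=e^\nu\big((\nu,\partial)+\nu^2/2\big),\qquad[H,(\nu,\partial)]=\sum_ir_i(\nu,\beta_i)e^{\beta_i}.$$
Taking symbols gives $D\log E_\nu=p_\nu$ and
$$D^2\log E_\nu=\sum_ir_i(\nu,\beta_i)E_{\beta_i}.$$

Choose $\Lambda_j\in\hat{\mathfrak h}$ with $\Lambda_0=\Lambda$ and $\alpha_i(\Lambda_j)=\delta_{ij}$. Since $|\delta|=h$, their $\delta$-components can be fixed so that
$$\beta_i=\sum_j\alpha_j(\beta_i)\Lambda_j+\delta/h .$$
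Put $\tau_i=E_{-\Lambda_i}$. Specialize $\xi=\sigma+\Lambda-\sigma^2\delta/2$ and $e^\nu=e^{(\nu,\eta)}t^{(\nu,\xi)}$. Then $D=t\partial_t$ and $e^\delta=t$, so the $\tau_i$ satisfy the Toda system of Theorem 3.

The coefficients of $\tau_0$ are the leading homogeneous parts of (6). By Lemma 1 and Proposition 7, $Z_d(\sigma,1-\kappa,\kappa)$ has degree at most $-2dh$ in $(\sigma,\kappa)$. So $Z_d$ has no pole along $\varepsilon_1+\varepsilon_2=0$. Replacing $\sigma$ by $\kappa\sigma$ in (6) and letting $\kappa\to\infty$, we find
$$\tau_0=\sum_{n,d}\frac{e^{(\eta,n)}\,t^{(\sigma+n)^2/2+d}\,Z_d(\sigma+n,-1,1)}{l_n(\sigma,0,1)\prod_{\alpha>0}\alpha(\sigma)^{\alpha(n)}} .$$

Finally, $\mathsf G(x+1)=\Gamma(x)\mathsf G(x)$ gives
$$\frac{B(\sigma+n)}{B(\sigma)}=\frac1{l_n(\sigma,0,1)}\prod_{\alpha>0}\left(\frac{\Gamma(1-\alpha(\sigma))}{\Gamma(1+\alpha(\sigma))}\right)^{\alpha(n)} .$$
Both products over $\alpha>0$ are characters of $n\in Q$, so a shift of $\eta$ absorbs them. Multiplying each $\tau_j$ by $B(\sigma)^{(\Lambda_j,\delta)}$ preserves the system and gives the stated $\tau_0$. ∎
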